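\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\ba}{\mathbf{a}}

\title{Knots that are not slice in $\mathbb{CP}^2\#\mathbb{CP}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are knots, some of them topologically slice, that bound no smooth disk in the punctured $\CP^2\#\CP^2$, in any homology class. They bound no disk in any rational homology $\CP^2\#\CP^2$ either. The obstruction is the inequality $\alpha^2\le 4p+10$ for the class $\alpha$ of an immersed sphere with $p$ positive double points in such a manifold. It also gives a negative answer to a problem of Aceto--Castro--Miller--Park--Stipsicz. The main technical input is a quadratic relation among the Seiberg--Witten invariants of a 4-manifold with $b^+=1$, which we prove using non-abelian monopoles with two spinors.
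\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We work in the smooth category except where we say otherwise. A knot is \emph{slice in} a closed oriented 4-manifold $X$ if it bounds a properly embedded disk in $X^\circ=X\smallsetminus\mathring B^4$. The homology class of the disk is unrestricted.

Every knot is slice in $S^2\times S^2$ and in $\CP^2\#\overline{\CP}{}^2$ \cite{Norman}, while some knots are not slice in $\CP^2$ \cite{Yasuhara,MMRS}. In $2\CP^2=\CP^2\#\CP^2$ every knot bounds a locally flat disk \cite[Corollary~1.12]{KPRT}. Whether every knot bounds a smooth one has remained open; see the introduction of \cite{NQ}. We show that the answer is no.

By a \emph{rational homology $2\CP^2$} we mean a closed, connected, oriented 4-manifold with $b_1=0$ whose intersection form is positive definite of rank two. Let $D$ be the untwisted positive Whitehead double of the right-handed trefoil, and write $-J$ for the mirror image of a knot $J$.

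\begin{theorem}\label{thm:main}
Suppose that none of the integers $4p,4p+1,\ldots,4p+10$ is a sum of two squares. Then $-T(2,2p+1)$ and the topologically slice knot $-\#^pD$ are not slice in $2\CP^2$, nor in any rational homology $2\CP^2$. The hypothesis holds for a set of positive integers $p$ of density one, which contains $p=374$.
\end{theorem}

Floer homology bounds the square of a slice disk from below. The difficulty is to bound it from above. For divisible classes this can be done with branched covers, using signatures \cite{Rokhlin,HS} or the $\frac{10}{8}$-theorem \cite{Bryan}. Aceto, Castro, Miller, Park and Stipsicz \cite{ACMPS} used such a bound for the class $(2,6)$ to reprove that the $(2,1)$-cable of the figure eight knot is not slice. Characteristic classes are restricted by theorems on spin manifolds. These arguments say nothing about the remaining classes, all of which are represented by locally flat spheres in $2\CP^2$ \cite{LW}. The following bound applies to every class.

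\begin{theorem}\label{thm:immersed}
Let $X$ be a rational homology $2\CP^2$. If $\alpha\in H_2(X;\Z)$ is represented by a generically immersed sphere with $p$ positive double points and any number of negative ones, then
\[
\alpha^2\le 4p+10 .
\]
\end{theorem}

Connected sums of nodal rational curves represent each class in $2\CP^2$ with at most $\alpha^2/2$ double points, so the theorem gives the correct order of growth. It is a counterpart for $2\CP^2$ of the immersed Thom conjecture, proved for $\CP^2$ by Fintushel and Stern \cite{FS}. The constant $10$ cannot be lowered, since \cite[Section~3]{ACMPS} contains a rational homology $2\CP^2$ with an embedded sphere in the class $(1,3)$.

That class has minimal genus one in $2\CP^2$. Problem~3.1 of \cite{ACMPS} asks, for each class $(m,n)$ with $m,n>0$ and positive minimal genus, for a rational homology $2\CP^2$ in which the minimal genus is smaller. This is not always possible.

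\begin{corollary}\label{cor:problem}
The class $(3,2)$ has minimal genus one in $2\CP^2$, and it is not represented by an embedded sphere in any rational homology $2\CP^2$.
\end{corollary}

\begin{proof}
The connected sum of a cubic and a conic is a torus in this class, and $3^2+2^2>10$.
\end{proof}

To prove Theorem~\ref{thm:immersed} we trade the sphere for a negative definite piece, which produces a closed manifold with $b^+=1$. We then show that its outermost Seiberg--Witten classes are very rigid (Theorem~\ref{thm:extremal}). The method is localization on a moduli space of non-abelian monopoles, due to Pidstrigach--Tyurin \cite{PT} and developed by Feehan--Leness \cite{FL}. We use two spinors rather than one, so that the fixed loci are \emph{products} of Seiberg--Witten moduli spaces. No gluing theory for bubbles is needed. Our handling of bubbling under holonomy perturbations is modelled on Kronheimer's \cite{Kronheimer}.

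Part (1) of Theorem~\ref{thm:extremal} is a statement of simple type. The recent preprint \cite{ST} on the simple type conjecture also cites \cite{PT,FL}. We have not seen its argument and use nothing from it, and we claim no priority for any overlap in method.

We do not determine the minimal genus function of $2\CP^2$. Our argument counts double points and does not apply to handles; see Question~\ref{q:genus}.

\section{Obstructing sliceness of knots}\label{sec:knots}

Let $J_p$ denote either $T(2,2p+1)$ or $\#^pD$, with $p\ge1$. We use two properties of these knots. First, $J_p$ is unknotted by changing $p$ positive crossings, so it bounds an immersed disk in $B^4$ with $p$ positive double points. Second,
\begin{equation}\label{eq:Vi}
V_i(J_p)\ge (p-i)/2\qquad\text{for all } i\ge0 .
\end{equation}
For the torus knot, $V_i=\max\{0,\lceil (p-i)/2\rceil\}$. The knot Floer complex of $\#^pD$ differs from that of $T(2,2p+1)$ by an acyclic summand \cite{HKL}, so it has the same $V_i$.

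The next lemma is a routine use of correction terms; for torus knots compare \cite{OwSt}.

\begin{lemma}\label{lem:lower}
Let $X$ be a closed oriented 4-manifold with $b_1=0$ and intersection form $\langle1\rangle^{b}$. If $-J_p$ bounds an embedded disk in $X^\circ$ in the class $\alpha$, then $\alpha^2\ge4p$.
\end{lemma}

\begin{proof}
Put $n=\alpha^2$ and suppose first that $n>0$. The trace of $n$-surgery on $J_p$ embeds in $X$. Its complement, with the orientation reversed, is negative definite of rank $b-1$ and has boundary $S^3_n(J_p)$.

Choose an orthonormal basis in which the coordinates of $\alpha$ are nonnegative. Let $\epsilon\in\{0,1\}^b$ be the vector for which $\gamma=\alpha-\epsilon$ is characteristic. Then $i=\epsilon\cdot\alpha/2$ is an integer in $[0,n/2]$, and $\gamma\cdot\alpha=n-2i$. The Ozsv\'ath--Szab\'o inequality \cite{OS} and the Ni--Wu formula \cite{NW} give
\[
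-\gamma^2+\frac{(n-2i)^2}{n}+b-1\;\le\;4d(S^3_n(J_p),i)\;=\;\frac{(n-2i)^2}{n}-1-8V_i(J_p).
\]
Thus $8V_i\le\gamma^2-b\le n-4i$, and \eqref{eq:Vi} yields $n\ge4p$.

If $n=0$, tubing the disk to a line in $X\#\CP^2$ would give $1\ge 4p$, which is absurd.
\end{proof}

\begin{theorem}\label{thm:window}
Let $X$ be a rational homology $2\CP^2$. If $-J_p$ bounds a generically immersed disk in $X^\circ$ with $s$ double points, then some sum of two squares lies in the interval
\[
[\,4p-4s,\ 4p+4s+10\,].
\]
\end{theorem}

\begin{proof}
Let $\alpha$ be the class of the disk. The intersection form of $X$ is $\langle1\rangle^2$, so $\alpha^2$ is a sum of two squares. Capping off with the immersed disk for $J_p$ in $B^4$ gives a sphere with at most $p+s$ positive double points. Hence $\alpha^2\le4(p+s)+10$ by Theorem~\ref{thm:immersed}.

On the other hand, each double point of the disk can be removed by a connected sum with $\CP^2$, which raises the square by $0$ or $4$. So $\alpha^2+4s\ge4p$ by Lemma~\ref{lem:lower}.
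\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $s=0$. The knot $\#^pD$ has Alexander polynomial one, so it is topologically slice. Sums of two squares have density zero, by Landau's theorem. Finally, each of the integers $1496,\ldots,1506$ is either $3$ modulo $4$ or is divisible exactly once by one of the primes $3,7,11,19,47,751$.
\end{proof}

The same reasoning shows that the least number of double points of a disk in $(2\CP^2)^\circ$ is unbounded, even among topologically slice knots.

\section{Immersed spheres in rational homology $2\CP^2$}\label{sec:spheres}

We first state the gauge-theoretic input. Let $Z$ be a closed, connected, oriented 4-manifold with $b_1=0$ and $b^+=1$. We identify $H_2(Z;\Z)$ with $H^2(Z;\Z)$ and write $\Tor$ for its torsion subgroup. Fix an integral class $x$ with $x^2>0$. Fix also a metric, and let $\omega$ be the harmonic self-dual form with $\omega\cdot\omega=1$ and $\omega\cdot x>0$.

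For a spin$^c$ structure $\s$, let $c(\s)$ be its first Chern class modulo torsion. The Seiberg--Witten moduli space has expected dimension $2k(\s)$, where
\[
k(\s)=\tfrac18\big(c(\s)^2-\sigma(Z)\big)-1 .
\]
Let $\rho$ denote Clifford multiplication, and define a real self-dual form $q(\varphi)$ by $\rho(-2\pi i\,q(\varphi))=(\varphi\varphi^*)_0$. The equations are $D\varphi=0$ and $K^+=q(\varphi)+\eta$, where $K$ is the Chern form of the determinant line. On a solution,
\[
\int q(\varphi)\wedge\omega=c(\s)\cdot\omega-\int\eta\wedge\omega .
\]
We write $\SW_+(\s)$ for the invariant when this number is positive, and $\SW_-(\s)$ when it is negative.

Both invariants vanish if $k(\s)<0$, and they differ by $\pm1$ if $k(\s)\ge0$. For $\eta=0$, only finitely many $\s$ with $k(\s)\ge0$ admit solutions. See \cite{KM,Morgan} for these facts. So with finitely many exceptions, $\SW_+(\s)\neq0$ implies $c(\s)\cdot\omega\le0$, and $\SW_-(\s)\ne0$ implies $c(\s)\cdot\omega\ge0$. The form has signature $(1,b^-)$ and $c(\s)^2$ is bounded below on both supports. Hence $c(\s)\cdot x$ is bounded above on the support of $\SW_+$ and bounded below on the support of $\SW_-$. The support of $\SW_+$ is nonempty by wall-crossing. Put
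\[
h=\max\{c(\s)\cdot x\mid \SW_+(\s)\ne0\},
\]
and call $\s$ \emph{extremal} if $\SW_+(\s)\ne0$ and $c(\s)\cdot x=h$.

\begin{theorem}\label{thm:extremal}
Let $\s$ be extremal.
\begin{enumerate}
\item We have $k(\s)=0$.
\item Let $R\in x^\perp$ be the class of an embedded sphere of square $-2$. If $R$ is not, modulo torsion, a sum of two classes of square $-1$ in $x^\perp$, then $c(\s)\cdot R=0$.
\end{enumerate}
\end{theorem}

We also need the sphere relation of Fintushel and Stern.

\begin{lemma}[\cite{FS}]\label{lem:FS}
Let $C$ be the class of an embedded sphere with $C^2<0$. Suppose that $k(\s)\ge0$ and $|c(\s)\cdot C|\ge -C^2$, and let $\varepsilon$ be the sign of $c(\s)\cdot C$. Then $\SW_+(\s+\varepsilon C)=\pm\SW_+(\s)$.
\end{lemma}

The relation is usually quoted for $b^+>1$. It is proved by stretching along the lens space that bounds a neighborhood of the sphere, outside of which $\s$ and $\s+\varepsilon C$ agree. When $b^+=1$ the same proof applies, with a perturbation that is supported outside this neighborhood and is large enough to define $\SW_+$ for both structures.

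\begin{proof}[Proof of Theorem~\ref{thm:immersed}]
Put $n=\alpha^2$ and $m=n-4p$. We may assume that $m\ge6$. Homology classes are taken modulo torsion.

\emph{A manifold with $b^+=1$.} Blow up $X$ (with $\overline{\CP}{}^2$) at every double point. Let $E_1,\ldots,E_p$ and $E_1',\ldots,E_r'$ be the exceptional spheres of the positive and negative double points. The proper transform is an embedded sphere of square $m$. Blow up $m-1$ further points on it, with exceptional spheres $F_1,\ldots,F_{m-1}$. We obtain an embedded sphere
\[
S=\alpha-2\sum E_i-\sum F_j
\]
of square $1$. Replacing its neighborhood by a ball gives a closed manifold $Z$ with $H_2(Z)=S^\perp$. It has $b_1=0$, $b^+=1$ and $b^-=b:=p+r+m-1$. Let $x\in H_2(X)$ be a nonzero class orthogonal to $\alpha$. Then $x\in H_2(Z)$ and $x^2>0$.

The sphere $F_j$ meets $S$ once, so it becomes an embedded sphere in $Z$ in the class
\[
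R_j=F_j-S .
\]
We have $R_j^2=-2$ and $R_j\cdot R_l=-1$ for $j\ne l$. The sphere $E_i$ meets $S$ in two positive points, and $E_i'$ meets $S$ in two points of opposite signs. Tubing them to $F_1$ and $F_2$ along arcs in $S$ removes these intersections. This gives embedded spheres of square $-3$ in $Z$, in the classes
\[
C_i=E_i-F_1-F_2,\qquad C_i'=E_i'+F_1-F_2 .
\]
All of these classes lie in the negative definite lattice $x^\perp\subset H_2(Z)$.

\emph{No $R_j$ is a sum of two classes of square $-1$ in $x^\perp$.} The classes of square $-1$ span a diagonal orthogonal summand $U$ of $x^\perp$, and a class of square $-2$ lies either in $U$ or in $U^\perp$. So if one $R_j$ lies in $U$, they all do. There are at least five of them and their pairwise products are $-1$. This forces $R_j=u_j-u_0$ for pairwise orthogonal classes $u_0,\ldots,u_{m-1}$ of square $-1$.

Now $u_1\cdot S=0$, $u_1\cdot F_1=-1$, and $u_1\cdot F_j=0$ for $j>1$. Since also $u_1\cdot x=0$, we can write
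\[
u_1=\tfrac{\kappa}{n}\,\alpha+\sum a_iE_i+\sum a_i'E_i'+F_1
\]
with integers $\kappa,a_i,a_i'$. Let $s=\sum|a_i|$ and $t=\sum a_i^2$. The equations $u_1\cdot S=0$ and $u_1^2=-1$ read
\[
\kappa=-1-2\sum a_i,\qquad \kappa^2=n\Big(t+\sum (a_i')^2\Big).
\]
If $t=0$ then $n$ divides $1$, which is false. So $t\ge1$. Using $s\le t$ and $s^2\le pt$ we get
\[
nt\le(2s+1)^2\le4pt+4t+1 .
\]
This gives $m\le5$, a contradiction.

\emph{The extremal class.} Let $\s$ be extremal and put $c=c(\s)$. By Theorem~\ref{thm:extremal}, $c^2=9-b$, and $c\cdot R_j=0$ for all $j$.

Let $C$ be one of the $C_i$ or $C_i'$. If $|c\cdot C|\ge3$, then one of $\s\pm C$ is extremal by Lemma~\ref{lem:FS}. Its class is then orthogonal to $R_1$ as well, which is impossible because $C\cdot R_1\ne0$. Hence $c\cdot C=\pm1$.

The class $\tilde c=c+S$ is characteristic in the blow-up of $X$. It satisfies $\tilde c^{\,2}=10-b$ and $\tilde c\cdot S=1$. By the above,
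\[
\tilde c\cdot F_j=1,\qquad \tilde c\cdot E_i\in\{1,3\},\qquad \tilde c\cdot E_i'=\pm1 .
\]
Let $l$ be the number of indices with $\tilde c\cdot E_i=3$, and let $\gamma$ be the component of $\tilde c$ in $H_2(X)$. The two equations for $\tilde c$ become
\[
\gamma^2=10+8l,\qquad \gamma\cdot\alpha=n-2p+4l .
\]
Therefore $(\gamma-\alpha)^2=4p+10-n$. Since $X$ is positive definite, $n\le4p+10$.
\end{proof}

\begin{question}\label{q:genus}
Is there a constant $C$ such that $\alpha^2\le4g+C$ for every embedded surface of genus $g$ and class $\alpha$ in a rational homology $2\CP^2$?
\end{question}

For $g>0$ the surface cannot be blown down, so this would seem to need a version of the next section for manifolds with boundary. Our method also says nothing about $3\CP^2$, where the manifold $Z$ would have $b^+=2$.

\section{A quadratic relation}\label{sec:relation}

We keep the notation of the beginning of Section~\ref{sec:spheres}.

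\begin{proposition}\label{prop:relation}
Let $\s_1,\s_2$ be spin$^c$ structures with $c_i=c(\s_i)$, $k_i=k(\s_i)\ge0$ and $c_i\cdot x=h$. Let $e\in H^2(Z;\Z)$, and put
\[
k=k_1+k_2,\qquad n=k+\tfrac12\,e\cdot(c_2-c_1).
\]
Assume that $n>0$, and that $e\cdot\delta+\delta^2<0$ for every non-torsion class $\delta$ with $\SW_+(\s_1+\delta)\,\SW_+(\s_2-\delta)\ne0$. Then
\[
\sum_{t\in\Tor}\SW_+(\s_1+t)\,\SW_+(\s_2-t)=0 .
\]
\end{proposition}

If the product in the hypothesis is nonzero, then the maximality of $h$ forces both $\s_1+\delta$ and $\s_2-\delta$ to be extremal. In particular $\delta\cdot x=0$.

\begin{proof}[Proof of Theorem~\ref{thm:extremal}]
Regard $f(t)=\SW_+(\s+t)$ as a nonzero element of the group algebra $\Q[\Tor]$. This algebra has no nonzero nilpotents, so $f*f\ne0$.

(1) Suppose that $k(\s)>0$. Apply the proposition with $e=0$, $\s_1=\s$ and $\s_2=\s+t_0$, for each $t_0\in\Tor$. The hypothesis holds because $x^\perp$ is negative definite. We get $f*f=0$, a contradiction.

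(2) The number $c(\s)\cdot R$ is even. Suppose that it is nonzero, and orient $R$ so that it is positive. If it is at least $4$, then $\s+R$ is extremal by Lemma~\ref{lem:FS} and has $k>0$, contrary to (1). So $c(\s)\cdot R=2$. The reflection in the sphere is a diffeomorphism that fixes $x$ and takes $\s+t$ to $\s+R+t$. Hence $\SW_+(\s+R+t)=f(t)$.

Take $\s_1=\s$ and $\s_2=\s+R+t_0$. As $R$ is primitive, we can choose $e$ with $e\cdot R=1$, and then $n=1$. Suppose that $\s_1+\delta$ and $\s_2-\delta$ are extremal. By (1), $(c_1+2\delta)^2=c_1^2$ and $(c_2-2\delta)^2=c_2^2$. These equations give $\delta\cdot(R-\delta)=0$. By the assumption on $R$, the class $\delta$ is $0$ or $R$ modulo torsion. In the second case $e\cdot\delta+\delta^2=-1$. So the proposition applies, and again $f*f=0$.
\end{proof}

The rest of the paper proves Proposition~\ref{prop:relation}.

\subsection{The equations}

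Adding a multiple of $x$ to $e$ changes neither $n$ nor the hypothesis. We may therefore assume that
\begin{equation}\label{eq:large}
e^2>1,\qquad e\cdot x>0,\qquad e^2>c_2\cdot e+4k_2-4,
\end{equation}
and that
\begin{equation}\label{eq:minus}
\SW_-(\s)=0\quad\text{whenever}\quad c(\s)\cdot x<h-e\cdot x .
\end{equation}

Let $L$ be the line bundle with $c_1(L)=e$. For $\ell\ge0$ let $E_\ell$ be the $U(2)$-bundle with determinant $L$ and second Chern number $-\ell$. Then $p_1(\mathfrak{su}(E_\ell))=e^2+4\ell$. Let $S_1$ and $S_2$ be the spinor bundles of $\s_1-e$ and $\s_2$. Fix connections on $L$ and $\det S_1$, and a reference connection on $\det S_2$.

A \emph{configuration of level $\ell$} is a quadruple $\ba=(A,B,\varphi_1,\varphi_2)$ of class $L^6_1$, where
\begin{itemize}
\item $A$ is a unitary connection on $E_\ell$ inducing the fixed connection on $L$;
\item $B$ is a connection on $\det S_2$ in Coulomb gauge relative to the reference connection;
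\item $\varphi_i$ is a section of $S_i^+\otimes E_\ell$.
\end{itemize}
Such configurations are continuous. Put $\tau=c_2\cdot\omega-1$. The equations, with values in $L^6$, are
\begin{equation}\label{eq:main}
\begin{aligned}
&D\varphi_1=0,\qquad D\varphi_2=0,\\
&\rho\big((F_A^+)_0\big)=(\varphi_1\varphi_1^*)_{00}+(\varphi_2\varphi_2^*)_{00},\\
&\rho\big(F_B^++2\pi i\,\tau\omega\big)=(\operatorname{tr}_E\varphi_2\varphi_2^*)_0 .
\end{aligned}
\end{equation}
The subscript $00$ denotes the part that is traceless in both factors. Pairing the last equation with $\omega$ shows that $\varphi_2\ne0$ on every solution.

Let $\mathcal G$ be the group of determinant-one gauge transformations of $E_\ell$. It acts freely on configurations with $\varphi_2\neq0$. The torus $T=U(1)\times U(1)$ acts on the quotient by $(\varphi_1,\varphi_2)\mapsto(\lambda_1\varphi_1,\lambda_2\varphi_2)$, and $\pm(1,1)$ acts trivially.

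Modulo $\mathcal G$, the connection $A$ contributes $-2(e^2+4\ell)-6$ to the index of \eqref{eq:main}, and $B$ contributes $-1$. The complex indices of the two Dirac operators are
\[
2k_1+2+\tfrac12(e^2-c_1\cdot e)+\ell\qquad\text{and}\qquad 2k_2+2+\tfrac12(e^2+c_2\cdot e)+\ell .
\]
So the total index is
\begin{equation}\label{eq:index}
2k+2n+1-4\ell .
\end{equation}
For the system obtained by omitting $\varphi_1$, the index is
\begin{equation}\label{eq:indexN}
-e^2+c_2\cdot e+4k_2-3-6\ell\le0,
\end{equation}
where the inequality comes from \eqref{eq:large}.

Call $\ba$ \emph{split} if there is an $A$-parallel splitting $E_\ell=N\oplus N'$ such that each $\varphi_i$ takes values in one summand. Since $p_1>0$, the connection $A$ is not projectively flat, so the splitting is unique up to order. We order it so that $\varphi_1$ lies in $N$. The configuration has \emph{type I} if $\varphi_2$ lies in $N'$, and \emph{type II} if $\varphi_2$ lies in $N$. For $\varphi_2\ne0$, the stabilizer in $T$ of the class of $\ba$ is as follows.
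\begin{itemize}
\item If $\ba$ is not split, it is $\{\pm(1,1)\}$ when $\varphi_1\ne0$, and $U(1)\times\{\pm1\}$ when $\varphi_1=0$.
\item If $\ba$ is split and $\varphi_1\ne0$, it is the circle $\{(\lambda,\lambda^{-1})\}$ for type I, and $\{(\lambda,\lambda)\}$ for type II.
\item If $\ba$ is split and $\varphi_1=0$, it is $T$.
\end{itemize}

The connection $B$ is allowed to vary in order to obtain the following inequality.

\begin{lemma}\label{lem:proper}
There is a constant $c>0$ such that, pointwise,
\[
\big|(\varphi_1\varphi_1^*)_{00}+(\varphi_2\varphi_2^*)_{00}\big|^2+\big|(\operatorname{tr}_E\varphi_2\varphi_2^*)_0\big|^2\ \ge\ c\,\big(|\varphi_1|^2+|\varphi_2|^2\big)^2 .
\]
\end{lemma}

\begin{proof}
By homogeneity it suffices to show that the left side vanishes only at the origin. In suitable unitary bases, $\varphi\in\C^2\otimes\C^2$ equals $s\,e_1\otimes e_1+t\,e_2\otimes e_2$ with $s,t\ge0$. In the Pauli bases, $(\varphi\varphi^*)_{00}$ is the $3\times3$ matrix $\frac14\operatorname{diag}(2st,-2st,s^2+t^2)$. Its determinant does not depend on the choice of unitary bases. It is nonpositive, and it is negative when $s=t>0$. Moreover $(\operatorname{tr}_E\varphi\varphi^*)_0=0$ exactly when $s=t$.

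Suppose that the left side vanishes. The matrices of $\varphi_1$ and $\varphi_2$ are then opposite, so both determinants are zero. Since $s=t$ for $\varphi_2$, we get $\varphi_2=0$, and then $\varphi_1=0$.
\end{proof}

\subsection{Perturbations and compactness}

We need perturbations that are unaffected by the positions of bubbles. Let $O,O'\subset Z$ be balls. Let $\gamma_{y,y'}$ be a smooth family of paths from $y'\in O'$ to $y\in O$, such that $(y,y')\mapsto\gamma_{y,y'}(t)$ is a submersion for each $t$. Every path belongs to such a family. Let $\kappa(y,y')\colon (S_i^+)_{y'}\to\C$ be a smooth, compactly supported kernel. With $P^A$ denoting parallel transport, put
\[
\xi(y)=\big(1+\|\varphi_1\|_{L^2}^2+\|\varphi_2\|_{L^2}^2\big)^{-1/2}\int P^A_{\gamma_{y,y'}}\big(\kappa(y,y')\varphi_i(y')\big)\,dy' .
\]
This is a continuous section of $E_\ell$, bounded independently of $\ba$. It is $\mathcal G$-equivariant and depends smoothly on $\ba$. A trivialization of $L$ over $O$ gives $E_\ell|_O$ a quaternionic structure $j$. We call $\xi$ and $j\xi$ \emph{test sections}. They have weights $\lambda_i$ and $\lambda_i^{-1}$ under $T$.

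A \emph{term} is an expression of one of the forms
\[
\xi\otimes\psi,\qquad (\xi\,\xi'^*)_0\otimes\beta,\qquad \beta .
\]
Here $\xi,\xi'$ are test sections, $\psi$ is a smooth section of $S_i^-$, and $\beta$ is a smooth complex self-dual form. These can be added to a Dirac equation, to the equation for $A$, and to the equation for $B$, respectively. In the last two cases we take the real part. The \emph{weight} of a term is its character under $T$ relative to the equation it perturbs. The derivative of a term is a compact operator.

If $\varphi_2\ne0$, we can concentrate $\kappa$ to obtain a test section $\xi$ built from $\varphi_2$ that is nonzero near any given point. There $\xi$ and $j\xi$ frame $E_\ell$. Hence
\begin{equation}\label{eq:dense}
\text{the terms built from $\varphi_2$ alone, with the forms $\beta$, span a dense subspace of the target.}
\end{equation}

The functions $\int g\,\langle\xi,\xi'\rangle$, for $g$ smooth, are bounded and $\mathcal G$-invariant. Fix a countable family of them for which the paths, kernels and functions $g$ are dense. Together with $B\in L^2$ and the norms $\|\varphi_i\|_{L^2}$, we call these the \emph{coordinates}.

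\begin{lemma}\label{lem:separate}
The coordinates separate the $\mathcal G$-orbits of configurations with $\varphi_2\ne0$, of all levels.
\end{lemma}

\begin{proof}
Suppose that $\ba$ and $\ba'$ have the same coordinates. Then the pointwise inner products of their test sections agree. So $\xi(\ba)\mapsto\xi(\ba')$ defines a continuous isometry $u\colon E_\ell\to E_{\ell'}$. It commutes with $j$, so it has determinant one.

Concentrating the kernels shows that $u$ takes the transport of $\varphi_i$ along any path to the transport of $\varphi_i'$. Thus $u\varphi_i=\varphi_i'$. A unitary map in rank two is determined by its determinant and its value on one nonzero vector, so $u$ also commutes with parallel transport. Hence $u$ is a gauge equivalence.
\end{proof}

We give the union over $\ell$ of these orbit spaces the metrizable topology defined by the coordinates. The torus $T$ acts continuously on it.

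We perturb \eqref{eq:main} in two ways. First, choose terms $\sigma_1,\ldots,\sigma_J$, each either of weight zero or built from $\varphi_2$ alone. Add $\sum v_j\sigma_j$ to the equations, where $v\in V=\C^J$ is a \emph{new unknown}. Let $T$ act on $V$ so that the equations remain equivariant. The nontrivial weights of $V$ are among $\lambda_2^{\pm2}$ and $\lambda_1\lambda_2^{\pm1}$.

Second, add a fixed $T$-invariant perturbation
\[
\pi=\sum_{j\ge1} a_j\,|w_j|^2\,w_j'\,\sigma_j' .
\]
Here $\sigma_j'$ is a term. The factor $w_j$ is a monomial of weight $\lambda_2^2$ in the coordinates $\int g\langle\xi,\xi'\rangle$ and their conjugates. The factor $w_j'$ is a monomial in these, the functions $v_i/(1+|v|^2)^{1/2}$, and their conjugates, chosen so that $w_j'\sigma_j'$ has weight zero. We list a countable dense set of such summands. The sequence $(a_j)$ lies in a weighted $\ell^1$ space, with weights growing fast enough that $\pi$ is smooth and uniformly bounded.

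If $\ba$ is split or $\varphi_2=0$, then each $w_j$ vanishes, because its weight is nontrivial on the stabilizer. So $\pi$ and its derivative vanish at such configurations.

\begin{lemma}\label{lem:compact}
Let $(\ba_i,v_i)$ be solutions of the perturbed equations, with $v_i$ bounded. After passing to a subsequence, they have a common level $\ell$, and $v_i$ and the coordinates of $\ba_i$ converge to those of a solution of some level $\ell'\ge\ell$. If $\ell'=\ell$, the convergence is in $L^6_1$ modulo $\mathcal G$.
\end{lemma}

\begin{proof}
The perturbations are bounded in $L^\infty$. Write $\varphi=(\varphi_1,\varphi_2)$. Pair the Weitzenb\"ock formula, in its weak form, with $|\varphi|^{2j}\varphi$. By Lemma~\ref{lem:proper},
\[
\int|\varphi|^{2j}\big(|\nabla\varphi|^2+|\varphi|^4\big)\le C_j\int|\varphi|^{2j}\big(|\varphi|^2+|\nabla\varphi|\big)
\]
for every $j\ge0$. So $\varphi$, $F_A^+$ and $F_B^+$ are bounded in $L^r$ for every finite $r$, and $B$ is bounded in $L^r_1$. The Chern--Weil formula now bounds $\ell$ and $\|F_A\|_{L^2}$.

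Apply Uhlenbeck's gauge-fixing theorem \cite{Uhl82} and the usual interior estimates and patching \cite[Chapter~4]{DK}. Away from a finite set of points where $|F_A|^2$ concentrates, a subsequence converges modulo gauge, weakly in $L^6_1$ and strongly in $C^0$ on compact sets.

The limiting connection has finite energy and has $F^+\in L^r$. By \cite{Uhl85} and elliptic regularity, it extends as an $L^6_1$ connection on a bundle with determinant $L$; compare \cite[Section~3]{Kronheimer}. The limiting spinors lie in every $L^r$, and their images under $D$ are bounded. So they also extend in $L^6_1$. Only anti-self-dual curvature is lost in the limit. Hence the new bundle is $E_{\ell'}$ with $\ell'\ge\ell$, and equality holds only if there is no concentration.

For almost every $(y,y')$, the path $\gamma_{y,y'}$ misses the finite set. So each test section converges in every $L^r$ to the corresponding test section of the extended limit. The coordinates and the perturbations therefore converge, and the limit is a solution. If there is no concentration, the elliptic estimate gives strong convergence.
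\end{proof}

Thus the space of solutions with $\varphi_2\ne0$, modulo $\mathcal G$, is locally compact. Each level carries its usual topology, and the union of the levels $\ge\ell$ is closed. The subset $\{v=0\}$ is compact, because a limit with $\varphi_2=0$ would satisfy the unperturbed equation for $B$. This space does not record the positions of the bubbles, and that is why the drop $4\ell$ in \eqref{eq:index} will suffice.

\subsection{Split solutions}

For a split configuration write $c_1(N)=e+\delta$, so that $c_1(N')=-\delta$, and put $f=e+2\delta$. Then $\ell=e\cdot\delta+\delta^2$ and $f^2=e^2+4\ell>1$. The two spinors belong to the spin$^c$ structures
\[
(\s',\s'')=\begin{cases}(\s_1+\delta,\ \s_2-\delta)&\text{for type I},\\ (\s_1+\delta,\ \s_2+e+\delta)&\text{for type II}.\end{cases}
\]
Let $K_f$ and $K_B$ be the Chern forms of $N\otimes N'^{-1}$ and of $B$. For $v=0$ the curvature equations become
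\begin{equation}\label{eq:abelian}
K_f^+=q(\varphi_1)\mp q(\varphi_2),\qquad K_B^+=q(\varphi_2)+\tau\omega,
\end{equation}
with the upper sign for type I. Hence
\begin{equation}\label{eq:chamber}
\int q(\varphi_2)\wedge\omega=1,\qquad\int q(\varphi_1)\wedge\omega=f\cdot\omega\pm1 .
\end{equation}
Since $|f\cdot\omega|\ge\sqrt{f^2}>1$, the second number is nonzero and has the sign of $f\cdot x$. In particular, no split solution with $v=0$ has $\varphi_1=0$.

Let $\theta$ stand for a choice of $\delta$ and a type, and let $\Gamma\subset T$ be the corresponding circle. Let $\mathcal A_\theta$ be the space of such split configurations with $\varphi_1,\varphi_2\ne0$, modulo $\mathcal G$ and $T$. It is the product of the irreducible Seiberg--Witten configuration spaces of $\s'$ and $\s''$, so it has the homotopy type of $\CP^\infty\times\CP^\infty$. Let $M_\theta\subset\mathcal A_\theta$ be the compact set of solutions with $v=0$. The a priori bounds control $|f\cdot\omega|$, and $f^2>0$, so $M_\theta$ is empty for all but finitely many $\theta$.

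\begin{lemma}\label{lem:virtual}
The virtual class of $M_\theta$ in $H_*(\mathcal A_\theta;\Q)$ vanishes unless $\theta$ has type I and $\delta$ is torsion. In that case it is
\[
\SW_+(\s_1+\delta)\,\SW_+(\s_2-\delta)\,[\CP^{k_1}\times\CP^{k_2}].
\]
\end{lemma}

\begin{proof}
Let $K_1,K_2$ be the Chern forms of the two spin$^c$ connections. Then \eqref{eq:abelian} says that
\[
K_i^+=\sum_j m_{ij}\,q(\varphi_j)+\eta_i,\qquad (m_{ij})=\begin{pmatrix}1&\mp1\\ \mp1&2\end{pmatrix},
\]
for fixed forms $\eta_i$. Deform this matrix to the identity through positive definite matrices, changing the $\eta_i$ so that the numbers \eqref{eq:chamber} stay constant. The Weitzenb\"ock formula gives compactness throughout, and neither spinor can vanish. At the end the equations decouple. So the virtual class is $[\CP^{k(\s')}\times\CP^{k(\s'')}]$ multiplied by $\SW_+(\s')\SW_+(\s'')$ if $f\cdot x>0$, and by $\SW_-(\s')\SW_+(\s'')$ if $f\cdot x<0$.

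If $f\cdot x<0$, then $c(\s')\cdot x=h+(f-e)\cdot x<h-e\cdot x$, so $\SW_-(\s')=0$ by \eqref{eq:minus}. If $f\cdot x>0$ and the type is II, then $c(\s'')\cdot x=h+(e+f)\cdot x>h$, so $\SW_+(\s'')=0$. If $f\cdot x>0$ and the type is I, then the inequality $\ell\ge0$ and the hypothesis of the proposition show that the product vanishes unless $\delta$ is torsion.
\end{proof}

Let $\widehat M_\theta$ be the set of solutions $(\ba,v)$ modulo $\mathcal G$ such that $\ba$ is split of kind $\theta$ with $\varphi_1,\varphi_2\ne0$, the vector $v$ lies in the fixed subspace $V^\Gamma$, and the linearization of the full system is surjective. It does not depend on $\pi$. The quotient $\widehat M_\theta/T$ is an oriented manifold.

When $\widehat M_\theta$ contains all the solutions of kind $\theta$ with $v=0$, the Thom class of $V^\Gamma$ pulls back under $v$ to a class
\[
\vartheta_\theta\in H^*_c(\widehat M_\theta/T;\Q).
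\]
Its Poincar\'e dual maps to the virtual class in $H_*(\mathcal A_\theta;\Q)$. The next lemma takes the place of a gluing theorem.

\begin{lemma}\label{lem:kill}
We can choose $V$ so that the linearization is surjective at every split solution with $v=0$, and so that $\vartheta_\theta=0$ whenever the virtual class of $M_\theta$ is zero.
\end{lemma}

\begin{proof}
Enlarging $V$ preserves both properties. By \eqref{eq:dense}, it also makes the linearization surjective along any given compact set of split solutions. So we may treat one $\theta$ at a time. It suffices to show that the dual of $\vartheta_\theta$ bounds in the regular part of the solution space of the abelian equations, after adding finitely many terms of weight zero.

Let $\xi_i$ denote a test section built from $\varphi_i$ without using $j$. The terms $\xi_i\otimes\psi$ in the $i$th Dirac equation, the terms $(\xi_1\xi_1^*)_0\otimes\beta$, and the forms $\beta$ all have weight zero. Near any compact subset of $\mathcal A_\theta$, finitely many of them span every fiber of the bundle in which the abelian equations take values.

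Write $F$ for the section over $\mathcal A_\theta$ defined by these equations. Choose a finite-dimensional space $V_0$ of such terms that makes it regular along $M_\theta$. For a small regular value $v_0\in V_0$, the solutions with $v=v_0$ form a closed manifold $M'$ representing the dual of the Thom class. By assumption, $M'$ bounds a rational singular chain in $\mathcal A_\theta$.

Choose terms $\sigma_1,\ldots,\sigma_J$ as above that include a basis of $V_0$ and span every fiber over a neighborhood $\mathcal O$ of this chain. Put $G=L^6(Z)^J$ and
\[
\mathcal P=\Big\{(\ba,g)\in\mathcal O\times G\ \Big|\ F(\ba)+\sum g_j\sigma_j(\ba)=0\Big\}.
\]
This is a bundle of affine spaces over $\mathcal O$, so $M'$ bounds a chain in $\mathcal P$. The projection $P\colon\mathcal P\to G$ is Fredholm, and smooth functions are dense in $G$. We push the chain into the preimage of a finite-dimensional space by the standard argument for Fredholm maps \cite{Mukherjea}.

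Namely, choose a finite-dimensional space $G_0\supset V_0$ of smooth functions that is transverse to $P$ along the chain. The implicit function theorem gives an $\epsilon>0$ and points $r(y,g)\in\mathcal P$, depending continuously on $y$ in the chain and on $g$ with $\|g\|<\epsilon$, such that
\[
r(y,0)=y,\qquad P(r(y,g))-P(y)-g\in G_0 .
\]
For small $\epsilon$ the transversality persists at these points. The chain is compact. So there are a finite-dimensional space $G_1\supset G_0$ of smooth functions and a continuous function $g(y)$ that vanishes on $M'$, has $\|g(y)\|<\epsilon$, and satisfies $P(y)+g(y)\in G_1$. Then $y\mapsto r(y,g(y))$ is a chain with boundary $M'$ in the regular part of $P^{-1}(G_1)$. A smooth multiple of a term is a term, so $G_1$ provides the required enlargement of $V$.
\end{proof}

\subsection{Localization}

Fix $V$ as in Lemma~\ref{lem:kill}. From the space of solutions with $\varphi_2\ne0$, modulo $\mathcal G$, remove the points at which $\ba$ is split and either $\varphi_1=0$ or the linearization is not surjective. The removed set is closed. Indeed, the locus where $\ba$ is split is closed, being defined by stabilizers, and sequences of split solutions do not bubble. It is also disjoint from $\{v=0\}$. Call the remaining locally compact $T$-space $\mathcal Y$.

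By the list of stabilizers and the weights of $V$, every point of $\mathcal Y$ has stabilizer $\{\pm(1,1)\}$, except on the closed set
\[
\mathcal S=\mathcal N\sqcup\bigsqcup_\theta\widehat M_\theta .
\]
Here $\mathcal N$ is the fixed set of $\Gamma_0=U(1)\times\{1\}$. Each piece of $\mathcal S$ is open and closed in $\mathcal S$. Put $\mathcal Y^*=\mathcal Y\smallsetminus\mathcal S$.

We now choose $\pi$. Consider a point $(\ba,v)$ with $\ba$ not split. By Lemma~\ref{lem:separate}, every character of $T$ that is trivial on its stabilizer is the weight of a monomial $w'$ that is nonzero at this point. Likewise some $w$ of weight $\lambda_2^2$ is nonzero at $\ba$. By \eqref{eq:dense}, the summands of $\pi$ therefore span a dense subspace of the part of the target that is fixed by the stabilizer. At the points of $\mathcal Y^*$ where $\ba$ is split, the linearization is surjective already. So by the Sard--Smale theorem we can choose $\pi$ with the following two properties.
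\begin{itemize}
\item Level $\ell$ of $\mathcal Y^*/T$ is a manifold of dimension $d-4\ell$, where $d=2k+2n-1+\dim V$. This uses \eqref{eq:index}.
\item Each level of $\mathcal N/T$ is a manifold of dimension less than $\dim V^{\Gamma_0}$. This uses \eqref{eq:indexN}.
\end{itemize}

We use \v Cech cohomology with compact supports and rational coefficients. Level zero of $\mathcal Y^*/T$ is orientable, by \cite{Donaldson} and the complex orientations of the Dirac operators. Its complement is closed and has dimension at most $d-4$. So integration over level zero defines a homomorphism
\[
\textstyle\int\colon H^d_{T,c}(\mathcal Y^*)=H_c^d(\mathcal Y^*/T)\longrightarrow\Q .
\]

Let $u_1,u_2\in H^2(BT)$ correspond to the characters $\lambda_1,\lambda_2$. Since $\{v=0\}$ is compact and $n>0$, we can define
\[
\Theta=v^*(\operatorname{Thom}_TV)\cdot(u_1+u_2)^k\cdot u_1^{\,n-1}\ \in\ H^{d-1}_{T,c}(\mathcal Y).
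\]
By exactness of
\[
H^{d-1}_{T,c}(\mathcal Y)\longrightarrow H^{d-1}_{T,c}(\mathcal S)\xrightarrow{\ \partial\ }H^{d}_{T,c}(\mathcal Y^*),
\]
we have
\begin{equation}\label{eq:stokes}
\textstyle\int\partial(\Theta|_{\mathcal S})=0 .
\end{equation}

On the fixed set of a circle $\Gamma$, the class $v^*(\operatorname{Thom}_TV)$ is the product of $v^*(\operatorname{Thom}V^\Gamma)$ and the Euler class of $V/V^\Gamma$. On $\mathcal N$ the first factor comes from $H_c^{\dim V^{\Gamma_0}}(\mathcal N/T)$, which is zero for dimension reasons. On $\widehat M_\theta$ it comes from $\vartheta_\theta$. By Lemmas~\ref{lem:virtual} and~\ref{lem:kill}, only the pieces of type I with $\delta=t\in\Tor$ can contribute to \eqref{eq:stokes}.

Such a piece $\widehat M_t$ has level zero, so it has a neighborhood in $\mathcal Y$ that is a manifold. Its contribution is the integral of $\Theta$ over $S(\nu)/T$, where $\nu$ is its normal bundle. This space fibers over $\widehat M_t/T$, with weighted projective spaces $S(\nu_y)/\Gamma$ as fibers.

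The character $\lambda_1\lambda_2$ is trivial on $\Gamma$. So $u_1+u_2$ descends to $\mathcal A_\theta$, where it is, up to sign, the sum of the two standard generators. Thus $\vartheta_\theta\cdot(u_1+u_2)^k$ is a class of top degree on the base. By Lemma~\ref{lem:virtual}, its integral is
\[
\pm\binom{k}{k_1}\,\SW_+(\s_1+t)\,\SW_+(\s_2-t).
\]

The virtual representation $\nu_y-V/V^\Gamma$ of $\Gamma$ is the moving part of the index. The fixed part has dimension $2k+1$, so by \eqref{eq:index} the moving part has real dimension $2n$. Hence the remaining factor of $\Theta$, namely $u_1^{\,n-1}$ times the Euler class of $V/V^\Gamma$, has top degree on the fiber. Up to a fixed nonzero constant, its integral is the product of the weights of $V/V^\Gamma$ divided by the product of the weights of $\nu_y$. This ratio is nonzero. It depends only on the indices of the moving operators, so it is independent of $y$ and of $t$.

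It remains to compare orientations. Each $\mathcal A_\theta$ is connected, so for each $t$ there is a single sign relating the orientation of level zero to the product of the Seiberg--Witten orientations and the complex orientation of the moving part. For two splittings of $E_0$, Donaldson \cite[Proposition~3.25]{Donaldson} expresses the ratio of these signs in terms of intersection numbers of the difference of the classes $c_1(N)$. The ratio is $+1$ when this difference is torsion. So the sign does not depend on $t$.

Therefore \eqref{eq:stokes} says that a nonzero multiple of $\sum_{t\in\Tor}\SW_+(\s_1+t)\,\SW_+(\s_2-t)$ vanishes. This proves Proposition~\ref{prop:relation}. \qed

\end{document}
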